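# Gaiotto vectors, Nekrasov's partition function and refined topological recursion on Seiberg–Witten curves of type ADE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borot, Chidambaram and Umer proved that the Gaiotto vector of $\mathcal W(\mathfrak{gl}_r)$ at self-dual level is computed by topological recursion on a genus-zero degeneration of the Seiberg–Witten curve. We extend this simultaneously to the full Seiberg–Witten curve, to every ratio $\epsilon_1/\epsilon_2\in\mathbb C^*$, and to every simply laced Lie algebra. The correlators between two Gaiotto vectors satisfy a quadratic refined topological recursion, which we construct in arbitrary rank. At self-dual level it is the Chekhov–Eynard–Orantin recursion, and its free energies give the genus expansion of Nekrasov's partition function.

## 1. Introduction

### Known results

The main theorem of Borot–Chidambaram–Umer [BCU] concerns the Gaiotto vector of $\mathcal W(\mathfrak{gl}_r)$ at the self-dual level $\epsilon_1+\epsilon_2=0$. Its genus expansion is given by the Chekhov–Eynard–Orantin (CEO) topological recursion [EO1] on the *half Seiberg–Witten curve*
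$$\prod_{a=1}^r(Q_a-y)+\frac{\Lambda^r}{x}=0,\qquad \omega_{0,1}=y\,\frac{dx}{x}.$$
Other levels are left open there. For the full Seiberg–Witten curve, [BCU] record that the gauge-theoretic meaning of the CEO differentials is unknown, and that the free energies are expected to give Nekrasov's partition function [HK]. The best related results we know are these.

* Borot–Bouchard–Chidambaram–Creutzig [BBCC] treat type A at arbitrary level, for formal $\Lambda$ and on an unramified curve. They note that type E seems difficult because the generators of the $\mathcal W$-algebra are so complicated.
* Refined topological recursion has been defined for curves of degree two [CE, KO, Os]; see also [FO]. Chidambaram–Dołęga–Osuga [CDO] proved that it computes certain Whittaker vectors at arbitrary level, on genus-zero curves of degree two. They remark that analytic continuation extends to higher degree, but that no refined recursion is defined there.
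* Hock [Ho] computed the free energies of the half Seiberg–Witten curve, proving a conjecture of [BCU].
* For the full curve, genus zero is known [NO, NY, BE, Ch]. The all-genus statement has physical derivations and low-order checks [DV, AFKMY]. Tajik [Ta] checks it through genus one for $SU(2)$ and states it as a conjecture. Its five-dimensional analogue, in type A at self-dual level, belongs to the remodeling theorem [EO2, FLZ], which we do not use.

### What is new

We pair a Gaiotto vector of parameter $q$ with a Gaiotto covector of parameter $q'$.

1. For all ADE types and all levels, the genus expansion of the correlators converges on a domain independent of the genus. Its terms are meromorphic on the cameral Seiberg–Witten curve (Theorem 1).
2. These terms satisfy a quadratic refined recursion, which does not involve the generators of the $\mathcal W$-algebra (Theorem 2).
3. At self-dual level this is the CEO recursion. Its free energies of genus $g\ge2$ are those of Nekrasov's instanton partition function, plus a term independent of $qq'$ (Theorem 3). In type A that term is the perturbative part (Corollary 4).

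The theorem of [BCU] is the case of type A, $\epsilon_1+\epsilon_2=0$ and $q'=0$.

We expand as $\epsilon_1,\epsilon_2\to0$ with fixed ratio. We do not treat the regime with $\epsilon_1+\epsilon_2$ fixed, also proposed in [BCU]. In types D and E we do not evaluate the constant term in item 3.

The passage from Whittaker conditions to loop equations follows [BBCC, BCU]. The kernel is modelled on [CE]. Labelling cuts by simple roots is suggested by quiver matrix models [DV].

## 2. Setting and results

### 2.1 Gaiotto vectors

Let $\mathfrak g$ be simple of type ADE, with rank $\ell$, Coxeter number $h$, Cartan subalgebra $\mathfrak h\cong\mathfrak h^*$, Weyl group $\mathsf W$ and Weyl vector $\rho$. Roots satisfy $(\alpha,\alpha)=2$, and we write $f^\lambda=(\lambda,f)$. Let
$$p=(p_1,\dots,p_\ell):\mathfrak h\to\mathbb C^\ell$$
be basic invariants of degrees $2=d_1\le\dots\le d_\ell=h$, with $p_1(\zeta)=-\frac12(\zeta,\zeta)$. For $\mathfrak{sl}_r$ we take the elementary symmetric polynomials. The standard basis of $\mathbb C^\ell$ is $(\mathbf e_k)$.

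Fix a regular $Q\in\mathfrak h$ and $\beta\in\mathbb C^*$. With $\varepsilon$ formal, put
$$\epsilon_1=\beta\varepsilon,\qquad\epsilon_2=-\varepsilon/\beta,\qquad \hbar=\varepsilon^2,\qquad b=\beta-\beta^{-1}.$$
Let $J(x)=\sum J_mx^{-m-1}$ be the $\mathfrak h$-valued current with $[J^\lambda_m,J^\mu_n]=\hbar m(\lambda,\mu)\delta_{m+n,0}$. It acts on the Fock module with $J_0=Q+b\varepsilon\rho$. Put $D=x\partial_x$ and
$$j(x)=xJ(x)-b\varepsilon\rho=Q+\sum_{m\ne0}J_mx^{-m}.$$

For a simple root $\alpha$, let $J^\perp$ be the component of $J$ orthogonal to $\alpha$, and let
$$T^\alpha=\tfrac14:\!(J^\alpha)^2\!:+\tfrac{b\varepsilon}2\,\partial J^\alpha .$$
Let $\mathcal V_\alpha$ be the $\mathbb C[\varepsilon]$-span of the normally ordered PBW monomials in $T^\alpha$, $J^\perp$ and their derivatives. We use two known facts.

**(F1)** *Free-field realisation* (Feigin–Frenkel; see [FB, Ch. 15] and [BFN, App. B]). The $\mathcal W$-algebra has generators $W^k(x)=\sum W^k_mx^{-m-d_k}$ of conformal weight $d_k$, polynomial in $\epsilon_1,\epsilon_2$, of the form
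$$W^k=\ :\!p_k(J)\!:+\ \varepsilon\cdot(\text{normally ordered terms of degree}<d_k\text{ in }J,\partial J,\dots).$$
They lie in $\mathcal V_\alpha$ for every simple root $\alpha$.

**(F2)** *The AGT theorem* ([SV, MO] in type A, [BFN, Thm 1.4.1] in general). Over the field of rational functions of $Q,\epsilon_1,\epsilon_2$, there are a unique vector $\Gamma=\sum q^d\Gamma_d$ and covector $\Gamma'=\sum q'^d\Gamma'_d$ such that $\Gamma_d,\Gamma'_d$ have degree $d$, $\Gamma_0,\Gamma'_0$ are the vacua, and
$$W^k_m\Gamma=\delta_{k\ell}\delta_{m1}\,q\,\Gamma,\qquad \Gamma'W^k_{-m}=\delta_{k\ell}\delta_{m1}\,q'\,\Gamma'\qquad(m>0).\tag{1}$$
The pairing $Z=\langle\Gamma'|\Gamma\rangle$ is Nekrasov's instanton partition function of the pure gauge theory, with counting parameter proportional to $qq'$.

These vectors specialise to our numerical $Q,\beta$, over $\mathbb C((\varepsilon))$. Indeed, at $\epsilon_1=\epsilon_2=0$ the mode $W^k_{-m}$ is multiplication by $dp_k(Q)J_{-m}$ plus nonlinear terms, and $dp(Q)$ is invertible. So the PBW monomials in the $W^k_{-m}$ give a basis of each graded piece over the local ring at $(Q,0,0)$. Hence $\Gamma'$ has coefficients in that ring. By the dual argument, so does each $\Gamma_d$ after multiplication by a power of $\hbar$.

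Write $\langle\cdots\rangle=Z^{-1}\langle\Gamma'|\cdots|\Gamma\rangle$. By Wick's theorem, each coefficient in $q,q'$ of a correlator of fields is a rational function of their positions, independent of the ordering. Semicolons denote connected correlators. Identifying $\mathfrak h\otimes\mathfrak h=\operatorname{End}\mathfrak h$, the contraction of $j(x_1)$ with $j(x_2)$ is $\hbar\Delta$, where
$$\Delta(x_1,x_2)=\frac{x_1x_2}{(x_1-x_2)^2}\,\mathrm{Id}.$$

### 2.2 The curve and the kernel

Let $\mathcal A=\{\frac12<|x|<2\}$. The *mean* of $f$ is $\mathrm m[f]=\int_{|x|=1}f\,\frac{dx}{2\pi ix}$. By the implicit function theorem, for $|q|,|q'|<\delta_0$ there are a unique $u$ near $p(Q)$ and a unique holomorphic $\zeta:\overline{\mathcal A}\to\mathfrak h$ near $Q$ with
$$p(\zeta(x))=u+\Big(\frac qx+q'x\Big)\mathbf e_\ell,\qquad \mathrm m[\zeta]=Q.\tag{2}$$
The first equation defines the *cameral Seiberg–Witten curve*. Let $\mathcal C$ be the smooth compact model of its component containing the graph of $\zeta$.

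Put $M(x)=dp(\zeta(x))$ and $\Pi=\mathrm m[M^{-1}]$. Both are invertible if $\delta_0$ is small. For $|x|\neq1$ define
$$c(x)=-\Pi^{-1}\,\mathrm m_t\Big[M(t)^{-1}\frac{x}{t-x}\Big],$$
$$K(x_0,x)=M(x_0)^{-1}\Big(\frac{x}{x_0-x}+c(x)\Big),\qquad G(x_0,x)=K(x_0,x)M(x).\tag{3}$$
Then $K$ has mean zero in $x_0$. It vanishes at $x=0$ and $x=\infty$, since $c(0)=0$ and $c(\infty)=1$.

**Theorem 1.** *Let $Q$ be regular and $\beta\in\mathbb C^*$.*

*(a) There are expansions over $g\in\frac12\mathbb Z_{\ge0}$*
$$\langle j(x_1);\dots;j(x_n)\rangle=\sum_g\hbar^{g+n-1}w_{g,n},\qquad \log Z=\sum_g\hbar^{g-1}F_g,$$
*with $w_{0,1}=\zeta$ and $w_{0,2}(x_0,x)=D_xG(x_0,x)$.*

*(b) Put $v_{0,1}=0$, $v_{0,2}=w_{0,2}-\Delta$, and $v_{g,n}=w_{g,n}$ otherwise. All $v_{g,n}$ and $F_g$ converge to holomorphic functions for $|q|,|q'|<\delta_0$ and $x_i\in\mathcal A$. The $F_g$ vanish at $q=0$ and satisfy*
$$q\partial_qF_g=\frac12\,\mathrm m\Big[\operatorname{tr}v_{g-1,2}(x,x)+\sum_{g_1+g_2=g}(w_{g_1,1},w_{g_2,1})\Big]-\frac{\delta_{g0}}2(Q,Q).\tag{4}$$

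*(c) For fixed $q,q'$, each $w_{g,n}$ is a polynomial in the $x_i^{\pm1}$, $\zeta(x_i)$, $1/(x_i-x_k)$ and $1/\zeta^\alpha(x_i)$, with $\alpha$ running over the roots. In particular it is meromorphic on $\mathcal C^n$.*

By the grading, the correlators are invariant under $(x_i,q,q')\mapsto(tx_i,tq,q'/t)$. So only the product $qq'$ has to be small. When $q'=0$, every value of $q$ is covered.

### 2.3 The refined recursion

Write the product of all $\zeta^\alpha$ as $\operatorname{Disc}(p(\zeta))$. A Coxeter element has a regular eigenvector with eigenvalue $e^{2\pi i/h}$ [Ko], and $p_1,\dots,p_{\ell-1}$ vanish on it. Thus:

**(F3)** The fibre $p^{-1}(\mathbf e_\ell)$ consists of regular eigenvectors of Coxeter elements, with eigenvalue $e^{2\pi i/h}$.

As there are $\ell h$ roots, $s\mapsto\operatorname{Disc}(p(Q)+s\mathbf e_\ell)$ has degree $\ell$. Call $Q$ *generic* if it is regular and this polynomial has simple roots. This is a nonempty Zariski-open condition, because $\operatorname{Disc}$ is square-free.

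Assume that $Q$ is generic and $q\ne0$, and shrink $\delta_0$. The cover $x:\mathcal C\to\mathbb P^1$ then has $\ell$ branch points in $0<|x|<\frac12$. If $q'\neq0$ it has $\ell$ more in $2<|x|<\infty$. "Branch point" will always mean one of these.

The hypersurface $\operatorname{Disc}=0$ is singular wherever two independent roots vanish. So at a point of $\mathcal C$ over a branch point, exactly one pair $\pm\alpha$ vanishes on $\zeta$. There $(\zeta^\alpha)^2$ and $\zeta^\perp$ are holomorphic in $x$, and $(\zeta^\alpha)^2$ has a simple zero.

A *cut* is an arc $\gamma$ in $|x|<\frac12$ or $|x|>2$, joining $0$ or $\infty$ to a branch point $x_\gamma$. Choose one cut for each branch point, disjoint except at $0,\infty$ and straight near these two points. Then $\zeta$ extends to the complement $\mathcal D\subset\mathbb C^*$ of the cuts. The system is *admissible* if, for each $\gamma$, the positive root $\alpha_\gamma$ vanishing on $\zeta(x_\gamma)$ is simple.

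Let $C_\gamma$ be the positively oriented boundary of a thin neighbourhood $N_\gamma$ of $\gamma\setminus\{0,\infty\}$ that is a sector near $0$ or $\infty$. For $I=(x_1,\dots,x_n)$ put
$$\begin{aligned}\operatorname{Rec}^\alpha_{g,n}(x;I)={}&v^{\alpha\alpha}_{g-1,n+2}(x,x,I)+2b\,D_xw^\alpha_{g-\frac12,n+1}(x,I)\\&+\sideset{}{'}\sum_{\substack{g_1+g_2=g\\I_1\sqcup I_2=I}}w^\alpha_{g_1,1+|I_1|}(x,I_1)\,w^\alpha_{g_2,1+|I_2|}(x,I_2).\end{aligned}$$
The superscripts apply to the slots at $x$, and the prime excludes terms containing $w_{0,1}$.

**Theorem 2.** *Let $Q$ be generic, $q\ne0$ and $\beta\in\mathbb C^*$. Admissible systems of cuts exist. For any of them, and all $(g,n)\ne(0,0),(0,1)$,*
$$\boxed{\;w_{g,n+1}(x_0,I)=-\sum_\gamma\int_{C_\gamma}\frac{G(x_0,x)\,\alpha_\gamma}{4\,\zeta^{\alpha_\gamma}(x)}\;\operatorname{Rec}^{\alpha_\gamma}_{g,n}(x;I)\,\frac{dx}{2\pi ix}\;}\tag{5}$$
*for $x_0,\dots,x_n$ outside the $\overline{N_\gamma}$. The integrals converge absolutely.*

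This is a recursion on $2g+n$. Together with (4), it computes every $F_g$ from the curve and the number $b$.

For example, take $\mathfrak{sl}_2$ and $a=Q^\alpha$. Then $w^\alpha_{1/2,1}=-bD\log\zeta^\alpha$. To first order in $qq'$ one finds $F_0=2qq'/a^2$ and $F_1=2b^2qq'/a^4$. This agrees with the one-instanton term $2qq'/\big(\hbar(a^2-b^2\hbar)\big)$.

### 2.4 The self-dual level

Let $b=0$. Tensor $\Gamma$ and $\Gamma'$ with the vacuum of one more free boson, of any charge, so that $j$ takes values in $\hat{\mathfrak h}=\mathfrak h\oplus\mathbb C$. In the new direction this adds a constant to $w_{0,1}$ and a copy of $\Delta$ to $w_{0,2}$. Nothing else changes.

For each cut, take a small disc in $\mathcal C$ about $(x_\gamma,\zeta(x_\gamma))$, with involution $\sigma=s_{\alpha_\gamma}$. Choose $\lambda\in\hat{\mathfrak h}$ for that disc with $(\lambda,\lambda)=(\lambda,\alpha_\gamma)=1$. On the union of the discs put
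$$\omega_{g,n}=w_{g,n}^{\lambda\cdots\lambda}\prod_i\frac{dx_i}{x_i},\qquad \Phi(z)=\frac12\int_{\sigma z}^z\omega_{0,1},$$
where each variable uses the $\lambda$ of its own disc. For $g\ge2$ the CEO free energy is
$$F_g^{\rm TR}=\frac1{2-2g}\sum_\gamma\operatorname{Res}_z\Phi(z)\,\omega_{g,1}(z),$$
with residues at the centres of the discs. For $q'=0$ we denote it by $F_g^{\rm half}(Q)$.

**Theorem 3.** *Let $b=0$, $Q$ generic and $q\neq0$.*

*(a) The $w_{g,n}$ vanish for $g\notin\mathbb Z$ and are $\mathsf W$-equivariant in each variable. The form $\omega_{0,2}$ has a double pole of biresidue $1$ on the diagonal and no other pole. For $2g-1+n>0$ the CEO recursion holds:*
$$\begin{aligned}\omega_{g,n+1}(z_0,I)=\sum_\gamma\operatorname{Res}_z&\frac{\frac12\int_{\sigma z}^z\omega_{0,2}(z_0,\cdot)}{\omega_{0,1}(z)-\omega_{0,1}(\sigma z)}\Big[\omega_{g-1,n+2}(z,\sigma z,I)\\&+\sum{}'\,\omega_{g_1,1+|I_1|}(z,I_1)\,\omega_{g_2,1+|I_2|}(\sigma z,I_2)\Big].\end{aligned}\tag{6}$$

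*(b) For $q'\ne0$ and $g\ge2$, one has $F_g^{\rm TR}=F_g+2F_g^{\rm half}(Q)$.*

In type A we have $\hat{\mathfrak h}=\mathbb C^r$, with charges $Q_1,\dots,Q_r$. The components of $w_{0,1}$ are the roots $y$ of
$$\Sigma:\qquad P(y)+\frac qx+q'x=0,$$
where $P$ is a polynomial close to $P_0(y)=\prod_a(Q_a-y)$. For $qq'\ne0$ this is the Seiberg–Witten curve, of genus $r-1$. Let $A_a$ be the lift of the unit circle to sheet $a$. Then (2) says $\oint_{A_a}y\,dx/x=2\pi iQ_a$.

**Corollary 4.** *Let $b=0$ and $q\ne0$, and suppose $P_0$ and $P_0'$ have simple roots. Run the CEO recursion on $(\Sigma,x,y\,dx/x,B)$, where $B$ is the fundamental bidifferential with zero $A$-periods, taking residues at the ramification points over $\mathbb C^*$. On the sheets $a_1,\dots,a_n$ over $\mathcal A$, the resulting differentials are $w_{g,n}^{a_1\dots a_n}\prod_i dx_i/x_i$. For $q'\ne0$ and $g\ge2$,*
$$F_g^{\rm TR}(\Sigma)=F_g-\frac{2B_{2g}}{2g(2g-2)}\sum_{a<a'}(Q_a-Q_{a'})^{2-2g},$$
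*where $B_{2g}$ is the Bernoulli number.*

The right side is the genus $g$ term of the full Nekrasov free energy, including its perturbative part [NO].

## 3. Proof of Theorem 1

Write $\langle A(x);I\rangle=\langle A(x);j(x_1);\dots;j(x_n)\rangle$. We use the standard formula for cumulants of products, combined with Wick's theorem.

**(P)** Let $A$ be a normally ordered product of derivatives of components of $j$, and let $X_1,\dots,X_n$ be fields at other points. Consider the partitions of the factors of $A$ and the $X_i$ in which every block contains a factor of $A$. Then $\langle A(x);X_1;\dots;X_n\rangle$ is the sum, over these partitions, of the product of the connected correlators of the blocks. In a block consisting only of two factors of $A$, the contraction is subtracted.

### The loop equation

Define $V_n$ by
$$\langle j(x_1);\dots;j(x_n)\rangle=\hbar^{n-1}\big(\delta_{n1}\zeta+\delta_{n2}\Delta+V_n\big).$$
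A normally ordered product of $n$ nonzero modes has expectation of order at least $n$ in $(q,q')$. Hence $V_n$ has order at least $n$. Its coefficients are Laurent polynomials in the $x_i$ over $\mathbb C((\varepsilon))$, with mean zero in each variable.

Put $U=(x^{d_k}W^k)_{k=1}^\ell$. By (F1), $U^k$ is $:\!p_k(j)\!:$ plus $\varepsilon$ times a normally ordered polynomial of degree $<d_k$ in the $D^mj$, with constant coefficients. Define $R_n$ and $S_n$ by
$$S_n(x;I):=\hbar^{-n}\langle U(x);I\rangle-\delta_{n0}\,p(\zeta(x))=M(x)V_{n+1}(x,I)+R_n(x;I).\tag{7}$$

*At each order in $q,q'$, the function $S_n$ is rational in $x\in\mathbb P^1$, with poles only at $x_1,\dots,x_n$.* To see this, let $\tilde U=U-(q/x+q'x)\mathbf e_\ell$. The expansion of $\langle\tilde U(x)j(x_1)\cdots j(x_n)\rangle$ at $x=0$ is obtained by letting $\tilde U$ act on $\Gamma$. The expansion at $\infty$ is obtained by letting it act on $\Gamma'$. By (1), neither has a pole. Connected correlators are combinations of such correlators with coefficients independent of $x$. With (2), this proves the claim.

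By (P), $R_n$ is a polynomial in $\varepsilon$ and in derivatives of $\zeta$, of $\Delta(x,x_i)$ and of the $V_m$. It has the following properties.

1. A term linear in the $V$'s either has a factor $\varepsilon$ or involves $V_m$ with $m\le n$.
2. Every term of $R_0$ without a factor $\varepsilon$ is at least quadratic in $V_1$.
3. Every term of the component $R^k_n$ has at most $d_k-1$ factors of the form $D^m\zeta$.

### Inversion

**Lemma 5.** *Let $v:\mathcal A\to\mathfrak h$ be holomorphic with mean zero. Suppose $S=Mv+R$ is rational on $\mathbb P^1$, with all its poles in $\mathcal A$. Let $\mathcal A'\Subset\mathcal A$ be a round annulus containing these poles, the unit circle and $x_0$. Then*
$$v(x_0)=\int_{\partial\mathcal A'}K(x_0,x)R(x)\frac{dx}{2\pi ix}.$$
*The same holds coefficientwise for formal series in $q,q'$.*

*Proof.* The form $KS\,dx/x$ is holomorphic on both complementary discs, so $S$ contributes zero. For $t\in\mathcal A'$, Cauchy's formula gives
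$$\int_{\partial\mathcal A'}\frac{x}{t-x}M(x)v(x)\frac{dx}{2\pi ix}=-M(t)v(t).$$
By (3), the contribution of $-Mv$ is therefore $v(x_0)-M(x_0)^{-1}\Pi^{-1}\mathrm m[v]=v(x_0)$. ∎

Applied to (7), the lemma gives
$$V_{n+1}(x_0,I)=\int_{\partial\mathcal A'}K(x_0,x)R_n(x;I)\frac{dx}{2\pi ix}.\tag{8}$$

### Existence of the expansion

Suppose some $V_{n+1}$ has a nonzero term $\varepsilon^e$ with $e<0$, at order $d$ in $(q,q')$. Take $d$ minimal. Only finitely many $V_m$ contribute at that order, so we can then take $e$ minimal, and then $n$ minimal.

Up to order $d$, the terms of $R_n$ nonlinear in $V$ involve only lower orders of $V$, so they have no negative powers of $\varepsilon$. Neither do the terms free of $V$. By property 1, the linear terms have only powers greater than $e$. This contradicts (8).

So $V_n=\sum_{g\ge0}\hbar^gv_{g,n}$. By property 2, (8) and induction on $d$, we get $v_{0,1}=0$.

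### Convergence

Let $R_{g,n}$ and $S_{g,n}$ be the coefficients of $\hbar^g$. Give $w_{g,m}$ the *weight* $2g+m-1$, which is zero only for $w_{0,1}$. Consider a term of (P) with $s$ blocks, for a monomial of $U$ with $m$ factors and prefactor $\varepsilon^e$. It contributes to $S_{g,n}$ only if the weights of its blocks add up to
$$2g+n-e-(m-s).$$
So the terms containing a $v$ of weight $2g+n$ add up to $Mv_{g,n+1}$, and $R_{g,n}$ involves only $v$'s of smaller weight. By (8) and induction, each $v_{g,n}$ is holomorphic for $x_i\in\mathcal A$ and $|q|,|q'|<\delta_0$. It is also locally holomorphic in $Q$.

As a function of $x_0$, the difference $D_xG(x_0,x)-w_{0,2}(x_0,x)$ is holomorphic on $\mathcal A$ and has mean zero. Its product with $M(x_0)$ is rational with no pole outside $\mathcal A$, because $Mw_{0,2}=S_{0,1}$. It vanishes by Lemma 5 with $R=0$.

The operator $q\partial_q$ acts on $\Gamma$ as the degree operator $\hbar^{-1}\sum_{m>0}(J_{-m},J_m)$. Hence
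$$\hbar\,q\partial_q\log Z=\tfrac12\,\mathrm m\big[\langle:\!(j,j)\!:\rangle\big]-\tfrac12(Q,Q).$$
This form of Matone's relation [Ma] gives the expansion of $\log Z$, formula (4), and the convergence of $F_g$. Parts (a) and (b) are proved.

### Algebraicity

Let $\mathcal O$ be the ring of functions on $\mathcal A$ generated by $x^{\pm1}$, the components of $\zeta$ and the $1/\zeta^\alpha$. Since $\det M$ is proportional to $\prod_{\alpha>0}\zeta^\alpha$, the entries of $M^{-1}$ lie in $\mathcal O$. Differentiating (2) shows that $\mathcal O$ is closed under $D$.

We show by induction on the weight that the components of $w_{g,n}$ lie in $\mathcal O^{\otimes n}[(x_i-x_k)^{-1}]$. These rings are closed under differentiation. By l'Hôpital's rule, an element holomorphic along a diagonal restricts there to an element of the ring with one variable fewer. So $R_{g,n}$ lies in such a ring.

Take $N$ large. Every Taylor coefficient in $q,q'$ of the holomorphic function $\prod_i(x-x_i)^NS_{g,n}$ is a polynomial in $x$ of degree at most $nN$. So the function itself is such a polynomial.

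Now $v_{g,n+1}=M^{-1}(S_{g,n}-R_{g,n})$. Therefore, as functions of $x_0$, the components of
$$\prod_{0\le i<k\le n}(x_i-x_k)^N\;v_{g,n+1}(x_0,I)$$
lie in a finite-dimensional space $E\subset\mathcal O$ independent of $I$. By symmetry, the same holds in every variable. A function that lies in $E$ in each variable separately lies in $E^{\otimes(n+1)}$. This proves (c). ∎

## 4. Proof of Theorem 2

**Lemma 6.** *Admissible systems of cuts exist, and the monodromy group is $\mathsf W$.*

*Proof.* We treat the disc $|x|<\frac12$. The outer disc is treated in the same way when $q'\neq0$.

The monodromy along the boundary is trivial. So the $\mathsf W$-cover defined by (2) descends topologically to the sphere obtained by collapsing the boundary to a point $*$. Choose any cuts. Their complement in the sphere is simply connected, and a section over it assigns a reflection to each cut. The product of these $\ell$ reflections in cyclic order is the monodromy about $0$ or its inverse.

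This product is a Coxeter element. Indeed, as $x\to0$, the vector $(x/q)^{1/h}\zeta(x)$ tends to a point of $p^{-1}(\mathbf e_\ell)$, and (F3) applies.

Braiding the cuts acts on the factorisation by Hurwitz moves. These act transitively on the factorisations of a Coxeter element into $\ell$ reflections (Deligne; see [Be, Prop. 1.6.1]). After braiding, and translating the section by an element of $\mathsf W$, the reflections are the simple ones. In particular the cover is connected.

It remains to arrange that the section equals $\zeta$ at $*$. By connectedness there is a loop at $*$, avoiding $0$ and the branch points, whose lift joins the value of the section to the value of $\zeta$. Push $*$ along this loop by an isotopy that fixes neighbourhoods of $0$ and of the branch points. The isotopy lifts to the cover. It carries the cuts and the section to new ones, with the same reflections and the required value at $*$. ∎

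Fix an admissible system. Let $\mathcal D_\delta$ be the set of points at distance at least $\delta$ from the cuts, in the metric $|dx/x|$.

**Lemma 7.** *Each $v_{g,n}$ extends holomorphically to $\mathcal D^n$ and is bounded on $\mathcal D_\delta^n$ for every $\delta>0$.*

*Proof.* We may take $\delta$ small. Constants may depend on $q,q',\delta$. Put $\tau(x)=(1+|q/x|+|q'x|)^{1/h}$. By (F3) and homogeneity, on $\mathcal D_\delta$,
$$D^m\zeta=O(\tau),\qquad M=O(\tau^{h-1}),\qquad M^{-1}\mathbf e_k=O(\tau^{1-d_k}).\tag{9}$$
When $q'=0$, these hold near $\infty$ because $\zeta(\infty)=Q$ is regular.

Let $x_0\in\mathcal D_\delta$, and let $x$ be at distance at least $\delta/2$ from $x_0$ and from the unit circle. We claim
$$K(x_0,x)\mathbf e_k=O(\tau(x)^{1-d_k}).\tag{10}$$
For $|x|<1$ we have $\tau(x)^h=O(1/|x|)$, so $c(x)=O(|x|)=O(\tau(x)^{-h})$. Also $x/(x_0-x)=O(\theta)$, where $\theta=\min(1,|x/x_0|)$. Since $\theta\,\tau(x)^h=O(1/|x_0|)=O(\tau(x_0)^h)$, we get
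$$\theta\le\theta^{(d_k-1)/h}=O\big((\tau(x_0)/\tau(x))^{d_k-1}\big).$$
With (9) this gives (10). For $|x|>1$, write the bracket in (3) as $x_0/(x_0-x)+(c(x)-1)$. If $q'\neq0$, argue symmetrically. If $q'=0$, both $K$ and $\tau(x)$ are bounded.

Now induct on the weight. In (8), replace $\mathcal A'$ by the union of $\{\frac23<|x|<\frac32\}$ and the balls of radius $\delta/2$ about $x_0,\dots,x_n$. The integral depends only on the homology class of the contour, so it continues $v_{g,n+1}$ holomorphically.

The new contour has bounded length, lies in $\mathcal D_{\delta/2}$, and stays $\delta/2$ away from every $x_i$. On it, $R^k_{g,n}=O(\tau^{d_k-1})$ by property 3, the induction hypothesis and Cauchy's estimates. By (10) the integral is bounded. ∎

The main step is to deduce Virasoro-type constraints at each branch point from the $\mathcal W$-constraints. For a field $A$ write
$$\langle A(x);I\rangle=\sum_g\hbar^{n+g}A_{g,n}(x;I),$$
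and give $A_{g,n}$ the weight $2g+n$. By (P) and Theorem 1(c), it is meromorphic on $\mathcal C^{n+1}$.

Fix a cut $\gamma$ and put $\alpha=\alpha_\gamma$. Call a function of $(x;I)$ *regular* if, for all $I\in\mathcal A^n$, it extends from $\mathcal D$ to a single-valued holomorphic function of $x$ near $x_\gamma$.

**Lemma 8.** *If $A\in\mathcal V_\alpha$, then every $A_{g,n}$ is regular.*

*Proof.* Induct on $\chi=2g+n$. The function $A_{0,0}$ is a differential polynomial in $(\zeta^\alpha/x)^2$ and $\zeta^\perp/x$, so it is regular.

Let $\chi>0$, and write $\equiv$ for equality modulo regular functions. For $A,B\in\mathcal V_\alpha$ we claim
$$(\varepsilon A)_{g,n}\equiv0,\qquad(\partial A)_{g,n}=\partial_xA_{g,n},\qquad (:\!AB\!:)_{g,n}\equiv A_{0,0}B_{g,n}+A_{g,n}B_{0,0}.\tag{11}$$
The first two are immediate. For the third, $\langle:\!AB\!:\!(x);I\rangle$ is the constant term at $x'=x$ of
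$$\sum_{I_1\sqcup I_2=I}\langle A(x');I_1\rangle\langle B(x);I_2\rangle+\langle A(x');B(x);I\rangle.$$
The sum gives the two stated terms, plus products of factors of weight $<\chi$. Let $X(x',x)$ be the coefficient of $\hbar^{n+g}$ in the last correlator.

Expand $B$ by (P), treating $A(x')$ as one of the other fields. The block containing $A$ contains $m\ge1$ factors of $B$ and a subset $I'\subseteq I$. It contributes a derivative of $A_{g',m+|I'|}(x';x,\dots,x,I')$. Counting powers of $\hbar$ gives $g'\le g-m$, so this factor has weight at most $\chi-m$. The other blocks do not depend on $x'$. By induction, $X$ is regular in $x'$ for generic $x\in\mathcal A$.

The function $X$ is meromorphic on $\mathcal C^2$. It is therefore invariant under $s_\alpha$ in its first variable, and has no pole along the divisor where that variable equals $z_\gamma=(x_\gamma,\zeta(x_\gamma))$. Exchanging $A$ and $B$ gives the same in the second variable. So near $(z_\gamma,z_\gamma)$ it descends to a meromorphic function of $(x',x)$. By Theorem 1(c), its only pole there is along $x'=x$. Its constant term along the diagonal is thus regular. This proves (11).

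Since $p$ is $s_\alpha$-invariant, $p(\zeta)=f\big(\frac14(\zeta^\alpha)^2,\zeta^\perp\big)$ for a polynomial map $f$. The PBW monomials spanning $\mathcal V_\alpha$ remain linearly independent at $\varepsilon=0$. So (F1) gives
$$W^k\in\ :\!f_k(T^\alpha,J^\perp)\!:+\ \varepsilon\mathcal V_\alpha.$$
The functions $W^k_{g,n}=x^{-d_k}S^k_{g,n}$ are regular. By (11), so is
$$df\cdot\big(T^\alpha_{g,n},\,J^\perp_{g,n}\big),$$
where $df$ is evaluated at $(T^\alpha_{0,0},J^\perp_{0,0})$. This matrix is regular. Its determinant is proportional to the product of $\zeta^{\alpha'}/x$ over the positive roots $\alpha'\ne\alpha$, which is nonzero at $x_\gamma$.

Hence $T^\alpha_{g,n}$ and $J^\perp_{g,n}$ are regular. By (11), so is $A_{g,n}$ for every $A\in\mathcal V_\alpha$. ∎

**Proof of (5).** By analytic continuation we may take $x_0,\dots,x_n\in\mathcal A$. Let $w=w_{g,n+1}(\cdot,I)$. Lemma 5 with $S=0$ gives
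$$w(x_0)=-\int_{\partial\mathcal A'}G(x_0,x)w(x)\frac{dx}{2\pi ix}.$$
By (3) and (9), $G=O(|x|^{1/h})$ at $0$ and $G=O(|x|^{-1/h})$ at $\infty$. By Lemma 7 we may therefore deform the contour onto the $C_\gamma$:
$$w(x_0)=\sum_\gamma\int_{C_\gamma}G(x_0,x)w(x)\frac{dx}{2\pi ix}.\tag{12}$$
Also $\operatorname{Rec}^{\alpha}_{g,n}/\zeta^{\alpha}$ is bounded on $C_\gamma$, by Lemma 7 and (F3). So (5) converges absolutely.

Fix $\gamma$ and $\alpha=\alpha_\gamma$. Since $\rho^\alpha=1$,
$$4x^2T^\alpha=\ :\!(j^\alpha)^2\!:+2b\varepsilon Dj^\alpha-b^2\hbar.$$
So Lemma 8 says that $w^\perp$ and $2\zeta^\alpha w^\alpha+\operatorname{Rec}^\alpha_{g,n}$ are regular. The restriction of $M$ to $\alpha^\perp$ and the vector $M\alpha/\zeta^\alpha$ are $s_\alpha$-invariant polynomials in $\zeta$, so they are regular too. Writing $w=w^\perp+\frac12w^\alpha\alpha$, we conclude that
$$H:=Mw+\frac{M\alpha}{4\zeta^\alpha}\operatorname{Rec}^\alpha_{g,n}=Mw^\perp+\frac{M\alpha}{4\zeta^\alpha}\big(2\zeta^\alpha w^\alpha+\operatorname{Rec}^\alpha_{g,n}\big)$$
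is regular.

By Theorem 1(c), both boundary values of $H$ continue analytically along $\gamma$. They agree near $x_\gamma$, so $H$ is holomorphic on $N_\gamma$. It is $O(\tau^{h-1})$ on the two bounding rays. Being algebraic, it has a Puiseux expansion, so the bound holds in the whole sector.

Cauchy's theorem now gives $\int_{C_\gamma}KH\,dx/x=0$. Substituting in (12) gives (5). ∎

## 5. The self-dual level

Throughout this section $b=0$, and $\alpha=\alpha_\gamma$ in sums over $\gamma$. Call $w_{g,n}$ *stable* if $2g-2+n>0$.

### Proof of Theorem 3(a)

The vanishing for $g\notin\mathbb Z$ follows from (5) by induction.

For $s\in\mathsf W$ we have $dp(s\zeta)=dp(\zeta)s^{-1}$. So $G$ is equivariant in its first variable. Hence so is $w_{0,2}$, and by symmetry it is equivariant in both.

Suppose the correlators of lower weight are equivariant. Then $\operatorname{Rec}^\alpha_{g,n}$ is $s_\alpha$-invariant, so the integrand of (5) is single-valued on $N_\gamma$. Therefore
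$$w_{g,n+1}(x_0,I)=-\sum_\gamma\operatorname*{Res}_{x=x_\gamma}\frac{G(x_0,x)\alpha}{4\zeta^\alpha(x)}\operatorname{Rec}^\alpha_{g,n}(x;I)\frac{dx}x.\tag{13}$$
The right side is $M(x_0)^{-1}$ times a rational function of $x_0\in\mathbb P^1$ with poles only at branch points. This proves equivariance. By (9) and symmetry, it also shows that stable correlators have poles only over branch points and vanish over $x=0$.

In the same way, since $Gw^\perp$ is regular, (12) becomes
$$w(x_0)=\sum_\gamma\operatorname*{Res}_{x=x_\gamma}\tfrac12\,G(x_0,x)\alpha\;w^\alpha(x)\frac{dx}x\qquad(w\text{ stable}).\tag{14}$$

On each disc, $M^{-1}$ has a simple pole, which is cancelled by $dx$. By equivariance, the singularities of $\omega_{0,2}$ at $z'=z$ and $z'=\sigma z$ are those of $dx\,dx'/(x-x')^2$, multiplied by $(\lambda,\lambda)=1$ and by $(\lambda,\sigma\lambda)=0$ respectively. This proves the claim on $\omega_{0,2}$.

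Write $\lambda=\mu+\alpha/2$ with $\mu\perp\alpha$, so that $\sigma\lambda=\mu-\alpha/2$. Let $\lambda_0$ be the vector used at $z_0$. Since $w_{0,2}=D_xG$,
$$\frac12\int_{\sigma z}^z\omega_{0,2}(z_0,\cdot)=\frac12(\lambda_0,G\alpha)\frac{dx_0}{x_0},\qquad\omega_{0,1}(z)-\omega_{0,1}(\sigma z)=\zeta^\alpha\frac{dx}x.$$
By equivariance and bilinearity, the bracket in (6) is
$$\big(\operatorname{Rec}^\mu_{g,n}-\tfrac14\operatorname{Rec}^\alpha_{g,n}\big)(dx/x)^2.$$
The term $\operatorname{Rec}^\mu_{g,n}$ is regular by Lemma 8, applied to fields linear and quadratic in $J^\perp$; the extra boson adds only regular terms. As $G\alpha/\zeta^\alpha$ is regular, this term has no residue. A residue in $z$ is twice the residue in $x$. So (6) is the $\lambda_0$-component of (13). ∎

### Proof of Theorem 3(b)

On each disc, $\Phi=\frac12\int_{x_\gamma}^x\zeta^\alpha\,dx/x$. For an equivariant function $f$, define
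$$\mathsf Df=\sum_\gamma\oint\Phi f^\alpha\frac{dx}{2\pi ix},\qquad\mathsf Lf=(\zeta,f)\big|_{x=0},$$
where the integrals run over small circles about the $x_\gamma$. In every use below, $(\zeta,f)=-(Mf)_1$ is rational in $x$ and finite at $0$. By definition,
$$(2-2g)F_g^{\rm TR}=\mathsf Dw_{g,1}.$$

*Step 1: the dilaton equation.* Following [EO1], we show that for $(g,n)\ne(0,0)$,
$$\mathsf D\,w_{g,n+2}(x_0,I,\cdot)=(1-2g-n)\,w_{g,n+1}(x_0,I).\tag{15}$$
If $x$ lies inside one of the circles, then $\mathsf Dw^\alpha_{0,2}(x,\cdot)=2D\Phi=\zeta^\alpha(x)$. This is the residue at the double pole. The branch points contribute nothing, because $\Phi=O((\zeta^\alpha)^3)$. By induction on the weight,
$$\mathsf D\operatorname{Rec}^\alpha_{g,n+1}(x;I,\cdot)=(2-2g-n)\operatorname{Rec}^\alpha_{g,n}+2\zeta^\alpha w^\alpha_{g,n+1}.$$
Inserting this in (13) and using (14) gives (15) when $w_{g,n+1}$ is stable. For $(g,n)=(0,1)$ the result is zero, as required, because $\operatorname{Rec}^\alpha_{0,1}=0$ and $G\alpha\,w^\alpha_{0,2}$ is regular.

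*Step 2: variation in $q$.* We show that
$$q\partial_qw_{g,n}(I)=\mathsf L\,w_{g,n+1}(\cdot,I)\quad(n\ge1),\qquad q\partial_qF_g=\mathsf Lw_{g,1}\quad(g\ge2).\tag{16}$$
The field $Y=\frac12:\!(j,j)\!:\ =-U^1$ has zero mode acting on $\Gamma$ as $\frac12(Q,Q)+\hbar q\partial_q$. By (1), the left sides of (16) are therefore the values at $x=0$ of the rational functions $Y_{g,n}=-S^1_{g,n}$.

By (P), $Y_{g,n}$ equals $(\zeta,w_{g,n+1})$ plus
$$\tfrac12\operatorname{tr}v_{g-1,n+2}(x,x,I)+\tfrac12\sum{}'\,\big(w_{g_1,1+|I_1|}(x,I_1),\,w_{g_2,1+|I_2|}(x,I_2)\big).$$
In the cases considered, these terms involve only stable correlators and the $w_{0,2}(x,x_i)$. All of these vanish over $x=0$. This proves (16).

*Step 3: comparison.* By (16), $q\partial_q\zeta^\alpha(x)=D_x\,\mathsf L\big(G(\cdot,x)\alpha\big)$. Hence
$$q\partial_q\Phi=\tfrac12\,\mathsf L\big(G(\cdot,x)\alpha\big),$$
since both sides are odd under $\sigma$ and have the same derivative in $x$.

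Differentiate $\mathsf Dw_{g,1}$ with the circles held fixed. By (14), the variation of $\Phi$ contributes $\mathsf Lw_{g,1}$. By (16) and (15), the variation of $w_{g,1}$ contributes $(1-2g)\mathsf Lw_{g,1}$. Therefore
$$q\partial_qF_g^{\rm TR}=\mathsf Lw_{g,1}=q\partial_qF_g.\tag{17}$$

*Step 4: the constant.* Split $F_g^{\rm TR}=F^{\rm in}+F^{\rm out}$ according to the inner and outer branch points.

By (13), for large $N$ the function $\operatorname{Disc}(p(\zeta))^NMw_{g,1}$ is a Laurent polynomial in $x$ of bounded degree. By Theorem 1(b), its coefficients are holomorphic in $(q,q')$, including at $q'=0$. So $F^{\rm in}$ is holomorphic for $0<|q|<\delta_0$ and $|q'|<\delta_0$. By scaling invariance it is a power series $\phi(qq')$, and $\phi(0)=F_g^{\rm half}$.

The substitution $x\mapsto1/x$, $q\leftrightarrow q'$ preserves $\zeta$ and changes the signs of $G$, $\Phi$ and $dx/x$. It thus preserves $w_{0,2}$ and (13), and exchanges $F^{\rm in}$ with $F^{\rm out}$. So $F_g^{\rm TR}=2\phi(qq')$ for $q'\ne0$.

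Finally, $F_g$ is a power series in $qq'$ without constant term. So (17) gives $F_g^{\rm TR}=F_g+2F_g^{\rm half}$. ∎

### Proof of Corollary 4

First let $Q$ be generic. By equivariance, $w_{g,n}^{a_1\dots a_n}$ depends only on the corresponding points of $\Sigma$. So the forms $w_{g,n}^{a_1\dots a_n}\prod dx_i/x_i$ descend to $\Sigma^n$.

The form with $(g,n)=(0,2)$ has zero $A$-periods. As in the proof of Theorem 3(a), its only pole over $\mathbb C^*$ is the standard double pole on the diagonal. It has no pole over $0$ or $\infty$, because $w_{0,2}$ vanishes there. This follows from (9), except over $\infty$ when $q'=0$, where it follows from the vanishing of the mean. So this form is $B$.

If $\alpha_\gamma$ is the $a$-th simple root, take for $\lambda$ the $a$-th standard basis vector of $\mathbb C^r$. The discs are then neighbourhoods of the ramification points of $\Sigma$ over $\mathbb C^*$. The derivation of (6) holds for any components in the remaining variables, so (6) is the CEO recursion on $\Sigma$.

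The formula for the free energy follows from Theorem 3(b) and Hock's theorem [Ho], which states
$$F_g^{\rm half}=-\frac{B_{2g}}{2g(2g-2)}\sum_{a<a'}(Q_a-Q_{a'})^{2-2g}.$$

Both sides of each identity are holomorphic in the parameters as long as the ramification over $\mathbb C^*$ stays simple. So the identities extend from generic $Q$ to all $Q$ in the statement. ∎

### Recovering the theorem of [BCU]

Write the $\mathfrak{gl}_r$ currents as $j_a+\bar j$, with $j$ traceless and $\bar j$ the extra boson. With $e_i$ the elementary symmetric polynomials,
$$\prod_{a=1}^r(t+j_a+\bar j)=\sum_{i=0}^r:\!e_i(j)\!:\ :\!(t+\bar j)^{r-i}\!:.$$
By (1), $\Gamma$ tensored with the vacuum of $\bar j$ therefore satisfies the Whittaker conditions of [BCU], with $\Lambda^r=q$.

For $q'=0$, the covector $\Gamma'$ is the vacuum. So $w_{g,n}\prod dx_i/x_i$ are exactly the correlators $\phi_{g,n}$ of [BCU]. Also $P=P_0$, so $\Sigma$ is the half Seiberg–Witten curve. Corollary 4 is then their main theorem, whose recursion presupposes simple ramification.
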